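\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,amsfonts,geometry}
\usepackage{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{assumption}[definition]{Assumption}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\hypersetup{colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tD}{\mathsf D}
\newcommand{\tU}{\mathsf U}
\newcommand{\tB}{\mathsf B}
\newcommand{\so}{\mathsf o}
\newcommand{\sq}{\mathsf q}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bS}{\boldsymbol\Sigma}

\title{\textbf{Uniformly hyperbolic maps without Lasota--Yorke inequalities and the limits of spectral certification}}
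\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The spectral theory of piecewise hyperbolic maps, and the certified computations
based on it, rely on hypotheses that control how discontinuities accumulate.
We show that such hypotheses cannot be dropped, even for uniformly hyperbolic,
volume-preserving bijections of a cube that are affine on finitely many pieces
bounded by nonsingular algebraic hypersurfaces.

A map of this kind can have infinitely many ergodic components.
It can be mixing with arbitrarily slow decay of correlations, so that its
transfer operator has no spectral gap and satisfies no Lasota--Yorke inequality
on any Banach space describing correlations.
For rational data in a fixed dimension, ergodicity and mixing are
$\Pi^0_2$-hard, so neither admits a complete system of finite certificates.
All three phenomena also occur for symplectic maps.

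The main step is a uniformly hyperbolic register that stores an unbounded
integer forever without error.
By coupling such registers we realize the connected components of the
configuration graph of any counter machine as the ergodic components of a map
in this class.
\end{abstract}

\noindent\textbf{MSC 2020:} 37C30, 37D20 (primary); 37A25, 37M25, 03D35 (secondary).

\section{Introduction and overview}
\label{sec:intro}

\paragraph{The input of spectral certification.}
Given a Lasota--Yorke inequality with explicit constants and a compatible
discretization, a computer can prove that a transfer operator has a spectral gap.
This strategy goes back to Liverani~\cite{Liverani2001}.
Nisoli~\cite{Nisoli2026} has recently developed it into a general a~posteriori
method, and lists piecewise hyperbolic maps in higher dimensions among its targets.
He also suggests, on the basis of impossibility results for abstract
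operators~\cite{ColbrookHansen2023}, that the required input cannot always be
available.
This raises a question about dynamics.
Does a uniformly hyperbolic map with sufficiently tame discontinuities always
satisfy a Lasota--Yorke inequality?
If it does not, can its mixing at least be certified in some other way?
We answer both questions negatively.

\paragraph{The complexity problem.}
Discontinuities cut unstable manifolds, and this competes with expansion.
The general results on finiteness of ergodic components, exponential mixing and
quasi-compactness for piecewise hyperbolic
maps~\cite{Sataev1992,Young1998,Chernov1999,DemersLiverani2008,BaladiGouezel2009,BaladiGouezel2010}
assume in some form that expansion wins; see~\cite{DemersLiverani2026} for the
corresponding theory for billiards.
For piecewise \emph{expanding} maps, tameness of the data can replace this assumption.
Buzzi~\cite{Buzzi2000} and Tsujii~\cite{Tsujii2000a} showed this for piecewise
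analytic maps of the plane, and Tsujii~\cite{Tsujii2001} for piecewise affine maps
on polyhedra in every dimension.
The counterexamples in~\cite{Tsujii2000b,Buzzi2001} are only of class $C^r$.
One might therefore hope that algebraic discontinuities are harmless in the
hyperbolic case too, especially when volume is preserved, so that the existence of
a physical measure is not in question.

We work with a class in which all these favourable features are present.
A \emph{wall} in $\R^d$ is the image of a polynomial graph
$\{y_1=p(y_2,\dots,y_d)\}$ under an invertible affine map.
It is a nonsingular algebraic hypersurface with two sides.
A set is \emph{elementary} if it is a finite Boolean combination of sides of walls.
Null sets are ignored throughout.

\begin{definition}\label{def:class}
A bijection $T$ of a bounded elementary set is an \emph{elementary map} if the set
has a finite partition into elementary pieces on each of which $T$ is affine with
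determinant one.
It is \emph{uniformly hyperbolic} if there are $C_0>0$, $\lambda>1$ and an
invariant splitting $\R^d=E^u_y\oplus E^s_y$ such that, for almost every $y$,
\[
\|DT^{n}|_{E^s_y}\|\le C_0\lambda^{-n},
\qquad
\|DT^{-n}|_{E^u_y}\|\le C_0\lambda^{-n}
\qquad(n\ge0).
\]
\end{definition}

Elementary maps preserve Lebesgue measure and have no distortion.
The transfer operator is $\mathcal Lf=f\circ T^{-1}$.

\paragraph{Infinitely many ergodic components.}

\begin{theorem}\label{thm:components}
There is a uniformly hyperbolic elementary map of $[0,1]^{16}$ with infinitely many
pairwise disjoint invariant elementary sets of positive volume.
Every root of unity is an eigenvalue of $\mathcal L$ of infinite multiplicity, with
eigenfunctions that are finite linear combinations of indicators of elementary sets.
\end{theorem}

For conservative hyperbolic maps with singularities, Pesin theory gives at most
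countably many ergodic components~\cite{KatokStrelcyn1986}.
Theorem~\ref{thm:components} shows that uniform hyperbolicity and algebraic data do
not improve ``countable'' to ``finite''.

\paragraph{Mixing without a rate.}
Assuming that the map is mixing does not restore the spectral theory.

\begin{theorem}\label{thm:slow}
There are uniformly hyperbolic elementary maps $T_t$ of $[0,1]^{36}$, $0<t<1$, and a
coordinate function $y_*$ with the following properties.
Put $\varphi=y_*-\frac12$ and $c_k(t)=\int\varphi\cdot\varphi\circ T_t^k$.
\begin{enumerate}
\item If $\log_2t$ is irrational, then $T_t$ is mixing.
Otherwise $T_t$ has infinitely many ergodic components of positive volume.
\item For every positive sequence $\psi(n)\to0$ there is a residual set of $t$ for
which $T_t$ is mixing and
\[
\limsup_{n\to\infty}\ \frac{1}{\psi(n)}\cdot\frac1n\sum_{k=0}^{n-1}|c_k(t)|=\infty .
\]
\end{enumerate}
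\end{theorem}

\begin{corollary}\label{cor:no-LY}
There is a mixing map $T_t$ with the following property.
Let $\mathcal A$ be a bounded operator on a complex Banach space $\mathcal B$, and
suppose that $c_k(t)=v^*(\mathcal A^kv)$ for some $v\in\mathcal B$,
$v^*\in\mathcal B^*$ and all $k\ge0$.
Then the essential spectral radius of $\mathcal A$ is at least one.
\end{corollary}

By Hennion's theorem~\cite{Hennion1993}, this excludes a Lasota--Yorke inequality
(with a contracting strong term and a compact embedding) on every anisotropic
space, and on every tower extension, that represents these correlations.

\paragraph{Mixing without a certificate.}
Call an elementary map \emph{rational} if its walls and branches are given by
rational coefficients.
Such a map is a finite object.

\begin{theorem}\label{thm:undecidable}
There are a dimension $d$ and an algorithm that assigns to each Turing machine $M$ a
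rational uniformly hyperbolic elementary map $T_M$ of $[0,1]^d$ such that:
\begin{enumerate}
\item if $M$ halts on every input, then $T_M$ is mixing;
\item otherwise $T_M$ is not ergodic.
\end{enumerate}
The constants $C_0,\lambda$ do not depend on $M$.
\end{theorem}

Halting on every input is $\Pi^0_2$-complete~\cite{Rogers1967}, and in particular
is not recursively enumerable.
Thus any procedure that issues only correct certificates of ergodicity fails to
certify some mixing $T_M$, even when it is given the exact map and its
hyperbolicity constants.

\paragraph{The general construction.}
Volume preservation rules out error correction, and the Hopf argument rules out
smooth first integrals.
An integer must therefore be stored in the position of the boundary of an invariant
set, and that boundary must be destroyed and rebuilt exactly, over and over.
Our register consists of planar sectors that shrink towards their vertices and grow
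back, in four staggered phases.
Its invariant sets are unions of boxes in certain monomials of the radii.
A sector cannot pass hyperbolically from shrinking to growing without scrambling
its radius.
We choose the monomials so that, whenever this happens, the monomial holding the
integer does not involve that radius.
The others then lie in a fixed range, where finitely many walls control them.

Coupling several registers gives the realization theorem,
Theorem~\ref{thm:realization}.
It produces a map whose ergodic components are exactly the connected components of
the configuration graph of a given counter system, and which is mixing on each of them.

\paragraph{Related approaches.}
The closest earlier counterexamples known to us are the expanding maps
of~\cite{Tsujii2000b,Buzzi2001}, which are neither analytic nor conservative, and the
conservative diffeomorphism with countably many components of Dolgopyat, Hu and
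Pesin~\cite{DHP2001}, which is not uniformly hyperbolic.
The device of expanding the slope inside a shrinking sector is due to Kruglikov and
Rypdal~\cite{KruglikovRypdal2006}.

Simulation of machines by piecewise affine maps goes back to
Moore~\cite{Moore1991}.
There a computation is an individual orbit, whereas we need it to determine the
behaviour of a set of positive volume under uniform hyperbolicity.
Our machines walk randomly on their configuration graphs, like Bennett's Brownian
computers~\cite{Bennett1982}, and the restart device in
Section~\ref{subsec:undecidable} is of the kind used for mortality problems
in~\cite{BBKPT2001}.
Noncomputability of invariant measures, for other classes of maps, is studied
in~\cite{GHR2011}.

\paragraph{Organization.}
Section~\ref{sec:template} gives criteria for hyperbolicity and mixing.
Section~\ref{sec:register} constructs the register, and
Section~\ref{sec:realization} proves the realization theorem.
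The results stated above are deduced in Section~\ref{sec:consequences}.
Appendix~\ref{app:symplectic} makes the examples symplectic.

\section{Hyperbolicity and mixing: two abstract criteria}
\label{sec:template}

We write $\N=\{0,1,\dots\}$.
Compositions, inverses and products of elementary maps are elementary.
For an integer $K\ge2$, the baker map of $[0,1)^2$ is
\[
b_K(\xi,\eta)=\Bigl(K\xi-k,\ \frac{\eta+k}{K}\Bigr),\qquad k=\lfloor K\xi\rfloor .
\]

\subsection{Products of planar matrices}

Our phase spaces are products of planes, and our derivatives permute these planes.
Hyperbolicity can thus be checked by following one plane at a time.
In a plane with coordinates $(r,x)$, call $r$ the \emph{radius} and $\xi=x/r$ the
\emph{slope}.
A \emph{step} is a map of one of the following types, with $k\in\{0,\dots,K-1\}$:
\begin{itemize}
\item[$\tD$:] $(r,x)\mapsto(r,Kx-kr)$, applied at a point of slope $\xi\in[0,1)$ with
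$k=\lfloor K\xi\rfloor$;
\item[$\tU$:] $(r,x)\mapsto(r,(x+kr)/K)$, applied at a point of slope in $[0,1)$, the
image having slope $\xi'$;
\item[$\tB$:] an affine map with linear part $\diag(K,1/K)$.
\end{itemize}
The linear part of a step is
\begin{equation}\label{eq:rank-one}
H=h\,(u\,\phi+E),\qquad \|E\|\le 2/K,
\end{equation}
where the scalar $h$, the column $u$ and the row $\phi$ are as follows.
\[
\begin{array}{c|cccc}
 & h & u & \phi & \det H\\ \hline
\tD & K & (0,1)^\top & (-\xi,1) & K\\
\tU & 1 & (1,\xi')^\top & (1,0) & 1/K\\
\tB & K & (1,0)^\top & (1,0) & 1
\end{array}
\]

Consider a two-sided sequence of steps $H_j$, with an invertible matrix $G_j$ applied
between $H_j$ and $H_{j+1}$.
Define the \emph{link}
\[
\ell_j:=\phi_{j+1}\,G_j\,u_j .
\]
Given $\lambda>1$, call $j$ \emph{regular} if $G_j=\varsigma\,\mathrm{Id}$ and one of
the following holds: $H_j,H_{j+1}$ are both of type $\tD$ and
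$0<\varsigma\le\lambda^{-2}$; or both are of type $\tU$ and $\varsigma\ge\lambda^2$.

\begin{assumption}\label{ass:word}
There are $\lambda>1$ and $c\in(0,1)$ such that:
\begin{enumerate}
\item $\|G_j^{\pm1}\|\le 1/c$ and $|\ell_j|\ge c$ for all $j$;
\item any interval of indices $j$ on which $H_{j+1}$ is always of type $\tD$, or always
of type $\tU$, contains at most two indices that are not regular.
\end{enumerate}
\end{assumption}

\begin{lemma}\label{lem:hyperbolic}
There is $K_0=K_0(c,\lambda)$ such that, under Assumption~\ref{ass:word} and for
$K\ge K_0$, the sequence $A_j:=H_{j+1}G_j$ is uniformly hyperbolic with rate $\lambda$
and a constant depending only on $c,\lambda$.
\end{lemma}

\begin{proof}
Implied constants depend only on $c$.
Choose $v_j\in\ker(\phi_{j+1}G_j)$ with $\det(u_j,v_j)=1$.
By Assumption~\ref{ass:word}(1), the bases $(u_j,v_j)$ and their duals are uniformly
bounded.
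In these bases, \eqref{eq:rank-one} and the adjugate formula give
\[
A_j=h_{j+1}\ell_j\bigl[\diag(1,0)+O(K^{-1})\bigr],
\qquad
A_j^{-1}=\frac{h_{j+1}\ell_j}{\det A_j}\bigl[\diag(0,1)+O(K^{-1})\bigr].
\]
Write vectors as $\alpha u_j+\alpha'v_j$.
For large $K$, the matrix $A_j$ preserves the cone $|\alpha'|\le|\alpha|$ and multiplies
$|\alpha|$ there by at least $\Lambda_j^+$, while $A_j^{-1}$ preserves the cone
$|\alpha|\le|\alpha'|$ and multiplies $|\alpha'|$ there by at least $\Lambda_j^-$.
Here, for some $c_1=c_1(c)\in(0,1)$, we may take
\[
\begin{array}{c|ccccc}
\text{type of }H_{j+1} & \tD,\text{ regular} & \tD,\text{ other}
 & \tU,\text{ regular} & \tU,\text{ other} & \tB\\ \hline
\Lambda_j^+ & c_1K & c_1K & \lambda & c_1 & c_1K\\
\Lambda_j^- & \lambda & c_1 & c_1K & c_1K & c_1K
\end{array}
\]
Indeed, at a regular index $\ell_j=\varsigma$ and $\det G_j=\varsigma^2$, which gives the
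two entries $\lambda$.
The other entries follow from the values of $h$ and $\det H$.

Take $K$ so large that $c_1K\ge\lambda^3/c_1^2$.
Fix one row of the table and $n$ consecutive indices.
If the value $c_1K$ occurs $p$ times, then the value $c_1$ occurs at most $2p+2$ times,
by Assumption~\ref{ass:word}(2).
The product of the $n$ values is therefore at least $(c_1/\lambda)^2\lambda^n$.

By compactness, at each index there is a line whose backward orbit stays in the first
cone, and a line whose forward orbit stays in the second.
The product bound shows that the first contracts backwards and expands forwards at
rate $\lambda$, and that the second does the opposite.
The two lines are thus distinct.
They consist of the vectors with bounded backward, respectively forward, orbit, so they
form an invariant splitting.
\end{proof}

\subsection{Mixing by random choices}

The following lemma is a form of classical arguments of Kakutani~\cite{Kakutani1951}
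and Foguel~\cite{Foguel1963}.

\begin{lemma}\label{lem:mixing}
Let $T_*$ and $R_0=\mathrm{Id},R_1,\dots,R_{N-1}$, with $N\ge2$, be measure-preserving
bijections of a probability space $\Omega$.
Suppose that every $f\in L^2(\Omega)$ invariant under all the $R_a$ is constant.
Then
\begin{equation}\label{eq:skew}
T(\omega,y)=\bigl(b_N\omega,\ R_{\lfloor N\omega_1\rfloor}T_*y\bigr)
\end{equation}
is mixing on $[0,1)^2\times\Omega$.
\end{lemma}

\begin{proof}
Put $Pf=\frac1N\sum_af\circ R_a\circ T_*$.
If $\|Pf\|_2=\|f\|_2$, strict convexity forces all the summands to be equal.
Then $f\circ R_a=f$ for every $a$, and $f$ is constant.

Let $\int f=0$ and $f_n=P^nf$.
The norms $\|f_n\|_2$ decrease, so $\langle(1-P^*P)f_n,f_n\rangle\to0$.
Since $0\le1-P^*P\le1$, it follows that $(1-P^*P)f_n\to0$ in norm.
A weak limit point $g$ of $(f_n)$ therefore satisfies $P^*Pg=g$.
It is constant and has mean zero.
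Hence $P^nf\to0$ weakly.

The digits $a_n(\omega)=\lfloor N(b_N^n\omega)_1\rfloor$, $n\in\mathbb Z$, are
independent, uniform, and determine $\omega$.
It suffices to test mixing on functions $\mathbf 1_A(\omega)f(y)$ with $A$ a cylinder.
After composing with a power of $T$ and expanding into a finite sum, we may assume
that the cylinders prescribe $a_0,\dots,a_{l-1}$.
Let $T_A$ be the composition of the $l$ fibre maps prescribed by $A$.
For real $f,f'$ and $n\ge l$,
\[
\int(\mathbf 1_Af)\cdot(\mathbf 1_{A'}f')\circ T^n
=N^{-2l}\,\langle f\circ T_A^{-1},P^{n-l}f'\rangle
\ \longrightarrow\ N^{-2l}\int f\int f' .
\qedhere
\]
\end{proof}

\subsection{Filling a cube}

Let $Y\subset[0,R]^{e}$ be an elementary set in a product of $e/2$ planes.
Let $\mathcal C$ be the cube of side $5R$ with lowest corner $(0,-4R,0,\dots,0)$.
Identify it with $[0,1]^e$ by a homothety and a translation, which changes no derivative.
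In the resulting coordinates $y$,
\begin{equation}\label{eq:position}
y_1\le\tfrac15,\qquad y_2\ge\tfrac45\qquad\text{on }Y .
\end{equation}

\begin{lemma}\label{lem:filling}
The set $O=\mathcal C\setminus Y$ carries an ergodic elementary map $B_O$ that applies
one or two steps of type $\tB$ to each plane.
\end{lemma}

\begin{proof}
Let $B$ act by $b_K$ on each plane.
On $B(Y)$ we have $y_2\le\frac15+\frac1K<\frac45$, so $B(Y)\cap Y=\emptyset$.
The first return map $B_O$ of $B$ to $O$ thus equals $B^2$ on $B^{-1}Y$ and $B$ elsewhere.
It is ergodic because $B$ is.
\end{proof}

\section{A uniformly hyperbolic register}
\label{sec:register}

Fix a \emph{base} $\theta\in(0,1)$ and put $I=(\theta,1]$.

\subsection{Monomial coordinates and cells}

Write $\R^{16}$ as a product of eight planes $\Pi_i,\Pi_i'$ with \emph{labels}
$i\in\mathbb Z/4$.
Let $r_i$ and $s_i$ be their radii.
Where all radii are positive, define $m_i,n_i>0$ by
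\begin{equation}\label{eq:mn}
m_i^{145}=\frac{r_{i+1}^{8}\,r_{i-1}^{9}}{s_{i+2}},
\qquad
n_i^{145}=\frac{s_i}{r_i^{12}} .
\end{equation}
Every level set of $m_i$, of $n_i$ or of a slope lies in a wall.
The vector
\[
(\Theta_0,\Theta_1,\Theta_2,\Theta_3)=(12,\,8,\,0,\,9)
\]
satisfies
\[
8\Theta_{i+1}+9\Theta_{i-1}-12\Theta_{i+2}=
\begin{cases}145,&i=0,\\0,&i\ne0.\end{cases}
\]
Since $(m_in_{i+2})^{145}=r_{i+1}^8r_{i-1}^9r_{i+2}^{-12}$, the inverse of
\eqref{eq:mn} is
\begin{equation}\label{eq:inverse}
r_i=\prod_{j\in\mathbb Z/4}(m_jn_{j+2})^{\Theta_{i-j}},
\qquad
s_i=n_i^{145}r_i^{12}.
\end{equation}
Thus the $m_i$, the $n_i$ and the eight slopes are coordinates.
Multiplying one $m_i$ or $n_i$ by $t>0$, with the other coordinates fixed, is a linear
map that acts on each plane as an integer power of $t$.
Let $D_j(t)$ be the map that multiplies $m_j$ by $t$.
By cyclic symmetry its determinant does not depend on $j$.

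Two features of these formulas drive the construction:
\begin{itemize}
\item[(F1)] $m_0$ does not depend on the planes of label $0$;
\item[(F2)] the radii of label $2$ do not depend on the coordinate $m_0$.
\end{itemize}

The phase space of the register is the elementary set
\[
Z=\bigl\{m_0,m_1\in(0,1],\quad m_2,m_3,n_0,\dots,n_3\in I,\quad
\text{all slopes in }[0,1)\bigr\}.
\]
By \eqref{eq:inverse}, $Z\subset[0,1]^{16}$.
For $a,b,L\in\N$ define
\[
Z_{a,b}=Z\cap\{m_0\in\theta^aI,\ m_1\in\theta^bI\},
\qquad
Z^L=\bigcup_{a+b=L}Z_{a,b},
\qquad
\Sigma^L=Z_{L,0},
\qquad
\Sigma=\bigcup_L\Sigma^L .
\]
The integer $L$ is the content of the register.

\subsection{Moving between cells}

Let $\beta$ fix all radii and apply $b_K$ to the four pairs of slopes belonging to
\[
(\Pi_1,\Pi_0),\quad(\Pi_2,\Pi_3),\quad(\Pi_1',\Pi_0'),\quad(\Pi_2',\Pi_3').
\]
This elementary map preserves each cell $Z_{a,b}$.
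It performs a step $\tD$ on the planes of labels $1,2$ and a step $\tU$ on those of
labels $0,3$.

The linear map $S=D_0(\theta)^{-1}D_1(\theta)$ has determinant one.
It maps $Z_{a,b}$ onto $Z_{a-1,b+1}$ when $a\ge1$.
On $\Pi_0,\Pi_1,\Pi_2,\Pi_3$ it acts by the scalars
\begin{equation}\label{eq:scalars}
\theta^{-3},\quad\theta^{4},\quad\theta^{8},\quad\theta^{-9},
\end{equation}
and on the planes $\Pi_i'$ by their twelfth powers.

Let $\pi$ permute the planes by lowering each label by one.
It has determinant one and satisfies $m_i\circ\pi=m_{i+1}$ and $n_i\circ\pi=n_{i+1}$.
Hence it maps $Z_{0,L}$ onto $Z_{L,0}$.

Following a plane in time, we see the labels $2,1,0,3,2,\dots$.
The plane shrinks under the labels $2,1$ and grows under the labels $0,3$.
At the two reversals the links of Section~\ref{sec:template} would vanish.
We repair this with two maps of $\Sigma$ that preserve $m_0$.

\subsection{The two reversals}

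\begin{lemma}\label{lem:twist}
There is an elementary map $\sigma$ of $\Sigma$, independent of $K$, with
$m_0\circ\sigma=m_0$, whose branches are linear and preserve each plane.
On the planes of label $0$, every branch has a nonzero upper right entry.
On the other planes, every branch is lower triangular with positive diagonal.
If $\theta$ is rational, then $\sigma$ can be chosen rational.
\end{lemma}

\begin{proof}
Let $\mathcal G\subset SL_2(\R)^8$ be the group of maps that are arbitrary on the two
planes of label $0$, are lower triangular with positive diagonal on the other six, and
preserve $r_1^8r_3^9/s_2$.
By (F1), the last condition places no restriction on the planes of label $0$.
It merely expresses the factor multiplying $s_2$ as a monomial in those multiplying
$r_1$ and $r_3$.
So $\mathcal G$ is a connected Lie group whose rational points are dense.

Let $\zeta\in(0,\infty)^7\times\R^8$ denote the coordinates other than $m_0$.
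Then $\Sigma=(0,1]\times\Delta$, where $\Delta=I^7\times[0,1)^8$ has compact closure.
Every $g\in\mathcal G$ preserves $m_0$ and commutes with all $D_0(t)$.
Wherever the radii remain positive, it therefore has the form
$(m_0,\zeta)\mapsto(m_0,g\cdot\zeta)$.

Any $\zeta$ can be sent to any $\zeta'$ in this way.
Indeed, in each plane there is a lower triangular matrix of determinant one taking the
component of $(1,\zeta)$ to that of $(1,\zeta')$.
The resulting map lies in $\mathcal G$, because both points have the same $m_0$.

For each $\zeta\in\overline\Delta$, choose $g$ with
$g\cdot\zeta\in\operatorname{int}\Delta\setminus\{\zeta\}$.
By compactness we obtain small open boxes $U_1,\dots,U_J$ with rational corners,
covering $\overline\Delta$, and elements $g_1,\dots,g_J\in\mathcal G$ such that
\begin{equation}\label{eq:swap}
g_j\cdot\overline{U_j}\ \subset\ \operatorname{int}\Delta\setminus\overline{U_j}.
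\end{equation}
This is an open condition on $(g_1,\dots,g_J)$.

For $\epsilon\in\{-1,0,1\}^J\setminus\{0\}$, consider the upper right entry of
\begin{equation}\label{eq:word}
g_J^{\epsilon_J}\cdots g_1^{\epsilon_1}
\end{equation}
on either plane of label $0$.
It is an analytic function on $\mathcal G^J$.
It does not vanish identically, as one sees by setting all factors but one equal to the
identity.
After a small perturbation we may thus assume that the $g_j$ are rational and that all
these finitely many entries are nonzero.

Let $\sigma_j$ equal $g_j$ on $(0,1]\times(U_j\cap\Delta)$, equal $g_j^{-1}$ on the image
of that set, and be the identity elsewhere.
By \eqref{eq:swap}, it is an elementary involution of $\Sigma$.
Put $\sigma=\sigma_J\circ\dots\circ\sigma_1$.
Each branch of $\sigma$ has the form \eqref{eq:word}.
The case $\epsilon=0$ does not occur, since it would require a point lying in none of
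the $U_j$.
\end{proof}

The other reversal is simpler.
By (F2) and \eqref{eq:inverse}, on $\Sigma$ we have $r_2>\theta^{58}$ and
$s_2>\theta^{841}$.
Put $\delta=\theta^{841}/2$.
Let $\tau:\Sigma\to\Sigma$ act on the two planes of label $2$ by
\[
(r,x)\mapsto
\begin{cases}(r,\ x+\delta),&x+\delta<r,\\ (r,\ x+\delta-r),&x+\delta\ge r,\end{cases}
\]
and trivially on the others.
This elementary map preserves all radii.
Both branches have a lower triangular linear part and the translation vector $(0,\delta)$.

\subsection{The register map}

Define $F:Z\to Z$ by
\[
F=
\begin{cases}
S\circ\beta &\text{on }Z_{a,b}\text{ with }a\ge1,\\
\tau\circ\sigma\circ\pi\circ\beta &\text{on }Z_{0,b}.
\end{cases}
\]
We call $\tau\circ\sigma\circ\pi$ the \emph{turn}.
A linear map is \emph{triangular} if it preserves each plane and is lower triangular
with positive diagonal on it.

\begin{proposition}\label{prop:register}
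The map $F$ is elementary, and the following hold.
\begin{enumerate}
\item $F$ permutes $Z_{L,0},Z_{L-1,1},\dots,Z_{0,L}$ cyclically, and
\begin{equation}\label{eq:return}
m_0\circ F^{L+1}=\theta^L\,m_1\qquad\text{on }\Sigma^L .
\end{equation}
\item Along every orbit, each plane satisfies Assumption~\ref{ass:word} with
$\lambda=1/\theta$ and a constant $c$ independent of $K$ and $L$.
\item Statement~\textup{(2)} persists if after each turn one may apply a map that keeps
the current point in $\Sigma$, taken from a fixed finite set of triangular maps.
\end{enumerate}
\end{proposition}

\begin{proof}
The two cases in the definition are separated by the single wall $m_0=\theta$.
The first maps $\{a\ge1\}$ onto $\{b\ge1\}$, and the second maps $\{a=0\}$ onto $\{b=0\}$.
So $F$ is elementary and permutes the cells as stated.
Starting in $\Sigma^L$, the first $L$ iterates multiply $m_1$ by $\theta^L$.
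Then $\pi$ renames it $m_0$, and $\sigma,\tau$ preserve it.
This proves (1).

We prove (2) and (3) together.
Between two applications of $\beta$, a plane undergoes either $S$, or a turn possibly
followed by a triangular map.
The matrices $G_j$ therefore range over a finite set independent of $K$.

In the case of $S$, the index is regular by \eqref{eq:scalars}, and the link is the
scalar by which $S$ acts.
At a turn, write $G=(G_{kl})$ for the matrix $G_j$.
There are four cases.
\begin{itemize}
\item \emph{Label $2\to1$, types $\tD\to\tD$.}
Here $G$ is lower triangular and $\ell_j=G_{22}\ne0$.
\item \emph{Label $1\to0$, types $\tD\to\tU$.}
Here $\ell_j=G_{12}$.
This is a positive multiple of the upper right entry of a branch of $\sigma$, so it is
nonzero by Lemma~\ref{lem:twist}.
\item \emph{Label $0\to3$, types $\tU\to\tU$.}
Here $G$ is lower triangular and $\ell_j=G_{11}\ne0$.
\item \emph{Label $3\to2$, types $\tU\to\tD$.}
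The position after the step $\tU$ is $r u_j$, with $0<r\le1$.
The position before the step $\tD$ is $rGu_j+(0,\delta')^\top$, where $\delta'>0$ ranges
over a finite set.
The row $\phi_{j+1}$ annihilates the latter position.
Hence $\ell_j=-\delta'/r$, and $|\ell_j|\ge\delta'$.
\end{itemize}
This gives Assumption~\ref{ass:word}(1).
A run of steps $\tD$ uses only the labels $2,1$, and a run of steps $\tU$ only the labels
$0,3$.
At most two steps of a run are therefore immediately preceded by a turn, which is
Assumption~\ref{ass:word}(2).
\end{proof}

\section{Counter systems as ergodic decompositions}
\label{sec:realization}

\subsection{Statement}

Take $\kappa\ge1$ registers, with bases $\theta_1,\dots,\theta_\kappa$.
Let $\bZ$ and $\bS$ be the products of their sets $Z$ and $\Sigma$.
For $L\in\N^\kappa$, define $\bZ^L$ and $\bS^L$ in the same way.
A superscript $(i)$ marks a coordinate of the $i$th register.

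\begin{definition}\label{def:counter}
A \emph{counter system} consists of such bases, a finite set $Q$ of states with a
distinguished state $\so$, and finitely many \emph{rules} $(q,q',\epsilon,\Gamma)$.
Here $q,q'\in Q$, $\epsilon\in\mathbb Z^\kappa$, and $\Gamma\subset\bS$ is an elementary
set that meets $\bS^L$ only if $L+\epsilon\in\N^\kappa$.

The \emph{configuration graph} is the undirected graph on $Q\times\N^\kappa$ in which
such a rule joins $(q,L)$ to $(q',L+\epsilon)$ whenever $\vol(\Gamma\cap\bS^L)>0$.
\end{definition}

On $\bS$, the conditions $L_i=0$ and $L_i\ge1$ are the two sides of the wall
$m_0^{(i)}=\theta_i$.
Increments, decrements and zero tests of an ordinary counter machine are therefore rules.

\begin{theorem}\label{thm:realization}
For every counter system there are a uniformly hyperbolic elementary map $T$ of
$[0,1]^{16\kappa+4}$ and a partition of this cube into elementary sets $X_v$ of positive
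volume, $v\in Q\times\N^\kappa$, with the following property.
The ergodic components of $T$ are the sets $\bigcup_{v\in\mathcal V}X_v$, where
$\mathcal V$ runs over the connected components of the configuration graph, and $T$ is
mixing on each of them.
\end{theorem}

\subsection{Construction}

Take one more plane, the \emph{control plane}.
Place in it unit squares $W_q$, $q\in Q$, side by side, with union $W$.
Put
\[
Y=\bZ\times W,\qquad Y_{q,L}=\bZ^L\times W_q .
\]
Embed $Y$ in a cube $\mathcal C=Y\sqcup O$ as in Lemma~\ref{lem:filling}.
This cube depends only on $\kappa$ and $|Q|$.

We define several elementary maps of $\mathcal C$.
Each is the identity on the points and coordinates not mentioned.

\paragraph{Basic maps.}
On $Y$, let $F_i$ be the register map acting on the $i$th register, and let $B_W$ act by
$b_K$ on each square $W_q$.
On $O$ we have the map $B_O$.
Put
\[
T_*=F_1\circ\dots\circ F_\kappa\circ B_W\circ B_O .
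\]

\paragraph{Exchanges.}
Suppose we are given states $q,q'$, an elementary set $\Gamma\subset\bS$, and a triangular
map $g$ with $g\Gamma\subset\bS$.
Choose small disjoint rectangles $V\subset W_q$ and $V'\subset W_{q'}$, and an affine
bijection $\iota:V\to V'$ with linear part $\diag(1/\det g,1)$.
The associated \emph{exchange} is the involution that swaps $\Gamma\times V$ and
$g\Gamma\times V'$ by means of $g\times\iota$.
It is elementary.
We use the following finite list of exchanges.
\begin{enumerate}
\item[(a)] For each rule $(q,q',\epsilon,\Gamma)$, the exchange in which $g$ multiplies
each $m_0^{(i)}$ by $\theta_i^{\epsilon_i}$.
\item[(b)] For each state $q=q'$ and each plane of each register, the two exchanges with
$\Gamma=\bS$ in which $g$ acts on that plane by $x\mapsto x/2$ and by $x\mapsto(x+r)/2$.
\item[(c)] For each register fix $\vartheta\in(\theta_i,1)$ with
$\log\vartheta/\log\theta_i$ irrational.
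For each state $q=q'$ and each of its seven coordinates
$\nu\in\{m_1,m_2,m_3,n_0,\dots,n_3\}$, take two exchanges.
The first multiplies $\nu$ by $\vartheta$ on $\bS\cap\{\nu>\theta_i/\vartheta\}$.
The second multiplies $\nu$ by $\vartheta/\theta_i$ on
$\bS\cap\{\nu\le\theta_i/\vartheta\}$.
\end{enumerate}
The exchanges (b) and (c) preserve every $Y_{q,L}$.

\paragraph{The gate.}
On the planes of label $0$, the branches of the maps $\sigma$ send the vertical line to
finitely many lines.
Choose $\gamma\in SL_2(\mathbb Q)$ such that both columns of $\gamma^{-1}$ have finite
slope less than $-1$ and lie on none of these lines.
Take a small box in $\bS^0\times W_\so$ and an affine map, with linear part $\gamma$ on
every plane, that carries it into $O$.
The \emph{gate} is the involution that swaps the box with its image by this map.

\medskip
List the identity, the maps $F_1,\dots,F_\kappa,B_W,B_O$, the exchanges and the gate as
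$R_0=\mathrm{Id},R_1,\dots,R_{N-1}$.
Define $T$ on $[0,1)^2\times\mathcal C$ by \eqref{eq:skew}.
With $\mathcal C$ identified with the unit cube, $T$ is an elementary map in dimension
$16\kappa+4$.
Put $\mathcal C_v=Y_v$ for $v\ne(\so,0)$, put $\mathcal C_{\so,0}=Y_{\so,0}\cup O$, and let
$X_v=[0,1)^2\times\mathcal C_v$.

The turns, the exchanges and the gate have been chosen independently of $K$.

\subsection{Uniform hyperbolicity}

\begin{proposition}\label{prop:T-hyperbolic}
For all sufficiently large $K$, the map $T$ is uniformly hyperbolic.
\end{proposition}

\begin{proof}
The derivative of $T$ is the direct sum of $\diag(N,1/N)$ and the derivative of the fibre
map.
Follow one plane of the fibre.
Each iterate of $T$ applies between one and four steps to it.
Between consecutive steps there is at most one of $S$ and the turn, followed by at most
one exchange or passage through the gate.
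So the $G_j$ belong to a finite set independent of $K$.
We check Assumption~\ref{ass:word} with $\lambda=\min_i\theta_i^{-1}$.

A register is in $\Sigma$ after an application of $F$ exactly when it has just turned.
An exchange can therefore act on a register only right after a turn.
All links of register planes inside $Y$ are thus covered by
Proposition~\ref{prop:register}(3).
In the control plane, and for all planes inside $O$, the steps have type $\tB$ and $G_j$
is diagonal.
The link is then its first diagonal entry.

It remains to examine the gate.
On leaving $Y$ we have $G_j=\gamma G'$, where $G'$ is the linear part of the turn, or the
identity in the control plane.
The link vanishes only if $G'u_j$ is parallel to the second column of $\gamma^{-1}$.
The direction of $G'u_j$ depends on the new label as follows.
\begin{itemize}
\item For label $1$ it is vertical.
\item For label $0$ it is one of the lines excluded in the choice of $\gamma$.
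\item For label $3$ it is that of the position, so its slope is in $[0,1]$.
\item For label $2$ it is that of the position minus $(0,\delta)$, so its slope is in
$[-\frac12,1]$.
\end{itemize}
In the control plane it is horizontal.
These directions form a compact set that misses the second column of $\gamma^{-1}$, so
the links are bounded away from zero.

On entering $Y$, the link is $\phi_{j+1}$ applied to the first column of $\gamma^{-1}$.
The kernel of $\phi_{j+1}$ is vertical or has slope in $[0,1]$, so these links are bounded
away from zero too.

A run of steps $\tD$, or of steps $\tU$, has at most one nonregular index at its start and
at most one at its change of label.
Thus Assumption~\ref{ass:word} holds with $c$ independent of $K$.
Apply Lemma~\ref{lem:hyperbolic} and take the direct sum over all planes.
\end{proof}

\subsection{Identification of the ergodic components}

\begin{proposition}\label{prop:invariants}
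A function $f\in L^2(\mathcal C)$ is invariant under all the $R_a$ if and only if it is
constant on $\bigcup_{v\in\mathcal V}\mathcal C_v$ for every connected component
$\mathcal V$ of the configuration graph.
\end{proposition}

\begin{proof}
These unions are preserved by every $R_a$, by construction.
Conversely, let $f$ be invariant.

Invariance under $B_O$ makes $f$ constant on $O$.
Invariance under $B_W$ gives $f(z,w)=f_q(z)$ for $w\in W_q$.
Each exchange then yields
\begin{equation}\label{eq:exchange}
f_{q'}(gz)=f_q(z)\qquad\text{for almost every }z\in\Gamma .
\end{equation}
By (b), the restriction of $f_q$ to $\bS$ is invariant under the doubling map in each slope.
By (c), it is invariant under an irrational rotation of the circle
$\R/(\log\theta_i)\mathbb Z$ in each coordinate $\log\nu$.
These maps are ergodic.
By Fubini's theorem, $f_q|_{\bS}$ depends only on $m_0^{(1)},\dots,m_0^{(\kappa)}$.

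Now use invariance under $F_i^{L_i+1}$ on $\bS^L$.
By \eqref{eq:return}, the value of $f_q$ is unchanged when $m_0^{(i)}$ is replaced by
$\theta_i^{L_i}m_1^{(i)}$.
These two quantities range independently over the same interval.
So $f_q$ does not depend on $m_0^{(i)}$ either, and it is constant on $\bS^L$.

Each $F_i$ permutes the cells of its own register cyclically.
Hence $f$ is constant on every $Y_{q,L}$.
By \eqref{eq:exchange} for the exchanges (a), the constants agree along the edges of the
graph.
The gate identifies the constants on $O$ and on $Y_{\so,0}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:realization}]
Choose $K$ as in Proposition~\ref{prop:T-hyperbolic}.
For each connected component $\mathcal V$, the set
$\Omega=\bigcup_{v\in\mathcal V}\mathcal C_v$ is invariant under $T_*$ and all the $R_a$.
By Proposition~\ref{prop:invariants}, Lemma~\ref{lem:mixing} applies to $\Omega$ with
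normalized volume.
\end{proof}

\section{Spectral and computational consequences}
\label{sec:consequences}

\subsection{Infinitely many components}

\begin{proof}[Proof of Theorem~\ref{thm:components}]
Take one register with $\theta=\frac12$, and apply Lemma~\ref{lem:filling} to $Y=Z$.
Let $T=F$ on $Z$ and $T=B_O$ on $O$.
By Proposition~\ref{prop:register} and Lemma~\ref{lem:hyperbolic}, this elementary map is
uniformly hyperbolic for large $K$.
The sets $Z^L$ are disjoint, invariant, elementary and of positive volume.
If $z^{L+1}=1$, then
\[
f_L=\sum_{b=0}^{L}z^{-b}\,\mathbf 1_{Z_{L-b,b}}
\]
satisfies $\mathcal Lf_L=zf_L$.
Each root of unity satisfies $z^{L+1}=1$ for infinitely many $L$.
\end{proof}

\subsection{Arbitrarily slow mixing}

\begin{proof}[Proof of Theorem~\ref{thm:slow}]
Take $\kappa=2$, $\theta_1=\frac12$, $\theta_2=t$ and $Q=\{\so,\sq\}$.
Put $\varrho=r_0^{(1)}/r_0^{(2)}$ and
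\[
\Gamma_t=\bS^{(0,0)}\ \cup\
\bigl\{z\in\bS:\ \varrho(z)\notin[\theta_1^{58},\theta_2^{-58}]\bigr\}.
\]
This set is elementary.
Use the three rules
\[
(\so,\so,(1,0),\bS),\qquad(\so,\so,(0,1),\bS),\qquad(\sq,\so,(0,0),\Gamma_t),
\]
and let $T_t$ be given by Theorem~\ref{thm:realization}.

(1) All vertices $(\so,L)$ are connected to each other.
By \eqref{eq:inverse}, the range of $r_0$ on $\Sigma^L$ is
$(\theta^{12L+58},\theta^{12L}]$.
The range of $\varrho$ on $\bS^L$ is therefore
\[
\bigl(2^{-L_1}/t^{L_2}\bigr)^{12}\cdot(\theta_1^{58},\theta_2^{-58}).
\]
So $(\sq,L)$ is joined to $(\so,L)$ unless $L\ne0$ and $t^{L_2}=2^{-L_1}$, in which case
it is isolated.
There is no such $L$ when $\log_2t$ is irrational, and there are infinitely many otherwise.

(2) Let $y_*$ be the coordinate $y_2$ of $\mathcal C$.
By \eqref{eq:position}, $\varphi\ge\frac3{10}$ on $X_{\sq,L}$.
Put
\[
\alpha_L(t)=\vol X_{\sq,L},
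\qquad
\varepsilon_L(t)=\vol(\Gamma_t\cap\bS^L)/\vol\mathcal C .
\]
A point can leave $X_{\sq,L}$ only through the exchange of the third rule.
So the volume that leaves in one iterate is at most $\varepsilon_L(t)$, and a set of volume
at least $\alpha_L-n\varepsilon_L$ remains for $n$ iterates.
Consequently
\[
2n\sum_{k<n}|c_k(t)|
\ \ge\ \int\Bigl(\sum_{k<n}\varphi\circ T_t^k\Bigr)^2
\ \ge\ \frac{9n^2}{100}\bigl(\alpha_L(t)-n\varepsilon_L(t)\bigr),
\]
and hence
\begin{equation}\label{eq:trap}
\frac1n\sum_{k<n}|c_k(t)|\ \ge\ \frac{\alpha_L(t)-n\varepsilon_L(t)}{25}.
\end{equation}
The functions $\alpha_L>0$ and $\varepsilon_L$ do not depend on $K$, the turns, or the
rectangles used in the exchanges.
They are continuous in $t$ by dominated convergence, because the defining inequalities
vary continuously and walls are null sets.

For $j\ge1$, let $\mathcal U_j$ be the set of $t$ such that the right side of
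\eqref{eq:trap} exceeds $j\psi(n)$ for some $L$ and some $n\ge j$.
This set is open.
It contains every $t=2^{-L_1/L_2}$ with $L_1,L_2\ge1$, since $\varepsilon_L(t)=0$ there
and $\psi(n)\to0$.
So it is dense.
The set $\bigcap_j\mathcal U_j\setminus2^{\mathbb Q}$ is residual and has the required
properties.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:no-LY}]
Take $t$ from Theorem~\ref{thm:slow}(2) with $\psi(n)=1/n$.
Then $c_k(t)\to0$ and $\sum_k|c_k(t)|=\infty$.
Suppose that the essential spectral radius of $\mathcal A$ is less than one.
The Riesz decomposition gives
\[
c_k(t)=\sum_jp_j(k)z_j^k+O(\rho^k)
\]
for some $\rho<1$, finitely many distinct $z_j$ with $|z_j|\ge1$, and polynomials $p_j$.
An exponential polynomial of this form tends to zero only if it vanishes identically.
Hence $c_k(t)=O(\rho^k)$, a contradiction.
\end{proof}

\subsection{Undecidability}
\label{subsec:undecidable}

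We use the following classical fact~\cite{Minsky1967}.
There is a fixed $\kappa_0$ such that every Turing machine $M$ can be effectively
translated into a deterministic machine $M_0$ with $\kappa_0$ counters which, started with
counter values $(n,0,\dots,0)$, halts exactly when $M$ halts on input $n$.
Each instruction of $M_0$ either increments a counter, or tests a counter for zero and
decrements it if it is positive.

\begin{proof}[Proof of Theorem~\ref{thm:undecidable}]
We must control all configurations, including those that occur in no legitimate run.
Add four counters to $M_0$, called \emph{input}, \emph{budget}, \emph{clock} and
\emph{scratch}.
Let $M_1$ be the following deterministic machine.
\begin{enumerate}
\item[I.] Empty the counters of $M_0$, the clock and the scratch counter.
Increment the budget.
Using the scratch counter, copy the input to the first counter of $M_0$ and the budget to
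the clock.
Go to the initial state of $M_0$.
\item[II.] Run $M_0$, testing the clock before each instruction.
If the clock is zero, go to the start of stage~I.
Otherwise decrement it and continue.
If $M_0$ halts, stop in the state $\so$.
\end{enumerate}
Form the counter system with all bases $\frac12$ whose rules are the instructions of $M_1$,
together with rules from $\so$ to $\so$ that increment each counter.
All vertices $(\so,L)$ are then connected to each other.

Stage~I is a finite sequence of loops, each of which runs one counter down to zero.
Stage~II runs down the clock.
From \emph{any} configuration, $M_1$ therefore reaches either $\so$ or the start of stage~I.
From the start of stage~I with input $n$, it runs $M_0$ on $n$ with increasing time limits.
It then reaches $\so$ exactly when $M$ halts on $n$.

If $M$ halts on all inputs, every configuration leads to $\so$, and the graph is connected.
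Otherwise the set of configurations from which $M_1$ never reaches $\so$ is nonempty.
Since $M_1$ is deterministic, no edge joins this set to its complement, and the graph is
disconnected.
Theorem~\ref{thm:realization} gives a map $T_M$ with properties (1) and (2), in dimension
$d=16(\kappa_0+4)+4$.

It remains to see that the construction is effective and uniform.
Fix once and for all a rational $\sigma$, the matrix $\gamma$, and $\vartheta=\frac23$.
Each rule changes at most one counter, by $\pm1$.
The linear parts of the exchanges thus belong to a finite set independent of $M$.
So the constant $c$ in Proposition~\ref{prop:T-hyperbolic} is independent of $M$, and one
value of $K$ and one pair of hyperbolicity constants serve for all machines.
The rectangles $V,V'$ and the box of the gate can be taken from a fixed finite list, up to
translation in the control plane.
What remains are rational translations, a rational homothety and the integer $N$, all of
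which are computed from the list of rules.
\end{proof}

\section{Discussion and scope}
\label{sec:discussion}

\paragraph{Where cutting catches up with expansion.}
On the cells with $a\ge n$, the map $F^n$ has $K^{4n}$ branches, indexed by the first $n$
digits of four slopes.
All their domains have the origin in their closure.
The scalars in \eqref{eq:scalars} have product one, so the unstable Jacobian of these
branches is also comparable to $K^{4n}$.
Near the origin, cutting and expansion are thus in exact balance.
The turns are arranged so that orbits can remain there forever.

\paragraph{Consequences for certification.}
The certification results of~\cite{Liverani2001,Nisoli2026} take a Lasota--Yorke
inequality or a truncation bound as a hypothesis, and our examples do not conflict with them.
They show that this hypothesis carries information that hyperbolicity, an invariant volume
and an exact algebraic description do not supply.
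By Theorem~\ref{thm:undecidable}, no other method can certify mixing for all maps of the
class from those data alone.

\paragraph{Dimension.}
We have not tried to minimize the dimension.
The planes $\Pi_i'$ serve only to make the walls nonsingular.
If they are deleted and one puts $m_i^{145}=r_{i+1}^8r_{i-1}^9r_{i+2}^{-12}$, the same
proof gives Theorem~\ref{thm:components} in dimension $8$ with semialgebraic pieces.

\paragraph{Limitations.}
The maps are discontinuous, and the construction uses curved walls.
We make no claim about polyhedral pieces, homeomorphisms or billiards.
Theorem~\ref{thm:undecidable} concerns ergodicity and mixing.
It does not settle whether exponential mixing, when it holds, always has a finite certificate.

\appendix
\section{Symplectic lifting}
\label{app:symplectic}

\begin{proposition}\label{prop:symplectic}
Theorems~\ref{thm:components}, \ref{thm:slow}, \ref{thm:undecidable}
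and~\ref{thm:realization}, and Corollary~\ref{cor:no-LY}, hold with maps whose branches
preserve the standard symplectic form, in at most twice the stated dimension.
In Theorem~\ref{thm:undecidable} the coefficients then lie in $\mathbb Q(\sqrt2)$.
\end{proposition}

\begin{proof}
Let $e=\dim\mathcal C$.
A shear $p_i\mapsto p_i+cp_j$, reduced modulo one, is an elementary map of $[0,1)^e$.
Every $A\in SL_e(\R)$ is a product of shears, so there is an elementary map $[A]$ of
$[0,1)^e$ all of whose branches have linear part $A$.
For rational $A$ it is rational and is computed by Gaussian elimination.
Take $[\mathrm{Id}]=\mathrm{Id}$.

Lift an elementary map $R$ of $\mathcal C$ to $\mathcal C\times[0,1)^e$ by
\[
\widehat R(y,p)=\bigl(Ry,\ [DR(y)^{-\top}]\,p\bigr).
\]
Its branches have linear parts $A\oplus A^{-\top}$, which preserve $\sum dy_i\wedge dp_i$.
The inverse transpose of a bounded uniformly hyperbolic sequence of matrices is uniformly
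hyperbolic, with the dual splitting.
This proves the claim for Theorem~\ref{thm:components}.

For Theorem~\ref{thm:realization}, replace $T_*$ and the $R_a$ by their lifts, and add the
rotations $p_i\mapsto p_i+\sqrt2\pmod1$ to the list of the $R_a$.
The skew product \eqref{eq:skew} preserves
$d\omega_1\wedge d\omega_2+\sum dy_i\wedge dp_i$.
It is uniformly hyperbolic, since the proof of Proposition~\ref{prop:T-hyperbolic} covers
every sequence of choices.
A function invariant under the enlarged list does not depend on $p$.
So Proposition~\ref{prop:invariants} and Lemma~\ref{lem:mixing} apply as before, with the
sets $X_v\times[0,1)^e$.
The deductions in Section~\ref{sec:consequences} are unchanged.
\end{proof}

\end{document}
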